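\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\proc}[1]{\medbreak\noindent\textit{#1}}
\newcommand{\ep}{\hfill$\square$\medbreak}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Orbit realization and ordered K-theory for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be any countably infinite amenable group. We construct a single free, strictly ergodic action of $G$ on the Cantor set such that every free ergodic measure-preserving action of $G$ has a strictly ergodic model with exactly the same orbits and the same ordered $K^0$-group. This combines the Jewett--Krieger theorem with a topological form of the Ornstein--Weiss theorem. We also prove that every free minimal Cantor action of $G$ shares its orbits and its ordered $K^0$-group with actions of all finite entropies, and with models of all its ergodic extensions. If the given action is a Toeplitz flow or an odometer, then every finite entropy is attained by a Toeplitz flow over the same odometer. The proofs do not require the orbits to be those of a single homeomorphism.
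\end{abstract}

\section{Introduction.}

A minimal homeomorphism of the Cantor set is classified up to strong orbit equivalence by its ordered $K^0$-group \cite{GPS}. This invariant says very little about the ergodic theory of the homeomorphism. Boyle and Handelman \cite{BH} found all entropies in the class of the dyadic odometer. Ormes \cite{O} realized in a given class every ergodic transformation that has the required rational eigenvalues, and Kornfeld and Ormes \cite{KO} treated families of transformations. Sugisaki \cite{S} found subshifts of every finite entropy in every class. H{\o}ynes \cite{H} built on this to characterize the $K^0$-groups of Toeplitz flows and to show that they are the same for every value of the entropy.

Both sides of this comparison make sense for an amenable group $G$. All free ergodic actions of $G$ are measurably orbit equivalent \cite{OW}, and they have strictly ergodic models by work of Rosenthal and Weiss (cf.\ \cite{W1}). If $G$ is residually finite, it has Toeplitz flows with prescribed entropy \cite{Kr} and with a prescribed simplex of invariant measures \cite{CP2}. What is missing is a classification of topological orbit structures. Giordano, Matui, Putnam and Skau obtained one for $\Z^d$ by showing that minimal actions are orbit equivalent to $\Z$-actions \cite{GMPS}. For free actions of general amenable groups the corresponding statement is an open conjecture. Elliott and Niu \cite{EN} have recently proved a version that is uniform over the invariant measures, but it does not control every orbit.

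In this paper we prove realization theorems for all amenable groups without classifying anything. We start from the idea of Boyle--Handelman and Ormes, which is to reorder the floors of a tower and leave its two ends alone. For a general group the two ends become the boundary of a F{\o}lner set, and a reordering must respect local constraints in all directions. We show that it suffices to relabel the interior of a tile so that \emph{every local pattern occurs exactly as often as before}. An infinite sequence of such relabellings converges to an action with the same orbits at every point (Proposition \ref{prop:limit}). Each theorem then becomes a problem about exact pattern counts.

The results are, to our knowledge, new already for $\Z^2$. They compare actions of the same group and do not settle the conjecture just mentioned. By $K^0$ we always mean the dynamically defined group of coinvariants; we make no claim about the full K-theory of the crossed product.

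\section{Main results}

Throughout, $G$ is a countably infinite amenable group. The terminology is explained in Section \ref{sec:def}. For continuous actions $\alpha,\beta$ of $G$ on the same Cantor set $X$ we write $\alpha\approx\beta$ if
\begin{itemize}
\item[(i)] $\alpha(G)x=\beta(G)x$ for every $x\in X$, and
\item[(ii)] $\alpha$ and $\beta$ have the same coboundaries in $C(X,\Z)$.
\end{itemize}
In that case $K^0(X,\alpha)=K^0(X,\beta)$ as ordered groups with order unit, and the two actions have the same invariant measures.

\begin{theorem}\label{th:universal}
There is a free, strictly ergodic action $\alpha$ of $G$ on the Cantor set $X$, with invariant measure $\mu$, that has the following property. For every free ergodic measure-preserving action of $G$ on a standard probability space $(Y,\nu)$ there is a free, strictly ergodic action $\beta\approx\alpha$ such that $(X,\mu,\beta)$ is measurably isomorphic to $(Y,\nu)$.
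\end{theorem}

\begin{theorem}\label{th:extension}
Let $\alpha$ be any free minimal action of $G$ on the Cantor set $X$, and let $\mu$ be an ergodic invariant measure. For every ergodic measure-preserving extension $(Y,\nu)$ of $(X,\mu,\alpha)$ there is a free minimal action $\beta\approx\alpha$ such that $(X,\mu,\beta)$ is measurably isomorphic to $(Y,\nu)$.
\end{theorem}

\begin{theorem}\label{th:entropy}
Let $\alpha$ be any free minimal action of $G$ on the Cantor set, and let $0\le t<\infty$. There is a free minimal action $\beta\approx\alpha$ of topological entropy $t$.
\end{theorem}

\begin{theorem}\label{th:toeplitz}
Let $Z$ be a free $G$-odometer. Let $(X,\alpha)$ be a minimal almost one-to-one Cantor extension of $Z$, for example a Toeplitz flow or $Z$ itself. For every $0\le t<\infty$ there is an action $\beta\approx\alpha$ that is conjugate to a Toeplitz flow over $Z$ of entropy $t$.
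\end{theorem}

\proc{Remark.} By Theorem \ref{th:universal}, any two free ergodic actions of $G$ have strictly ergodic models that are topologically orbit equivalent. By Theorem \ref{th:toeplitz}, the orbit structures and ordered $K^0$-groups of Toeplitz flows over $Z$ of entropy $t$ do not depend on $t$. For $G=\Z$ this is contained in \cite{H}.

\section{Basic concepts and definitions and key background results.}\label{sec:def}

\subsection{Dynamical systems}

We enumerate $G\setminus\{e\}=\{g_1,g_2,\dots\}$. A \emph{system} is a compact, metrizable, zero-dimensional space $\Sigma$ with a continuous $G$-action. We write $gx$ for $\alpha(g)x$. Invariant measures are probability measures, and \emph{strictly ergodic} means minimal and uniquely ergodic. The shift on $A^G$ is $(g\omega)(h)=\omega(hg)$. F{\o}lner sets are left F{\o}lner sets.

A \emph{labelling} is a continuous map $p$ into a finite set; on a measure space we only require measurability. We say that $p$ \emph{determines} $q$ if $q$ is a function of $p$. For $W\subseteq G$, the \emph{$W$-pattern} of $p$ at $\sigma$ is
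\[p^W(\sigma)=(p(g\sigma))_{g\in W}.\]
Its law under an invariant measure is the \emph{$W$-distribution} of $p$. Distributions are compared in the $\ell^1$-norm.

If $N_F(p)$ is the number of $F$-patterns that occur, then
\begin{equation}\label{eq:inf}
h(p)=\lim_{F\text{ F{\o}lner}}\frac{\log N_F(p)}{|F|}=\inf_{0<|F|<\infty}\frac{\log N_F(p)}{|F|}.
\end{equation}
The second equality is the infimum rule \cite{DFR}. The topological entropy of a system is the supremum of $h(p)$ over its labellings.

The \emph{coboundaries} of $(X,\alpha)$ form the subgroup of $C(X,\Z)$ generated by the functions $1_O-1_{\alpha(g)O}$, with $O$ clopen. The quotient is $K^0(X,\alpha)$. Its positive cone is the image of the nonnegative functions, and its order unit is the class of $1$.

An \emph{extension} of $X$ is a system $\Sigma$ with a continuous equivariant surjection $\pr\colon\Sigma\to X$. A \emph{section} is a continuous equivariant map $\lambda\colon X\to\Sigma$ with $\pr\,\lambda=\mathrm{id}$.

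\subsection{Tilings}

Let $X$ be a free system.

\begin{definition}
A \emph{tiling} is an equivalence relation $R$ on $X$, contained in the orbit relation, such that $T_R(x)=\{g: gx\,R\,x\}$ is finite and locally constant in $x$. For finite $F\subseteq G$ we put
\[\partial_FR=\{x: F\not\subseteq T_R(x)\}.\]
A class $C$ is \emph{$(F,\eps)$-invariant} if $|C\cap\partial_FR|<\eps|C|$.
\end{definition}

If $F$ and $H$ are symmetric and contain $e$, then
\begin{equation}\label{eq:bd}
H\,\partial_FR\subseteq\partial_{FH}R .
\end{equation}

A tiling lifts to any extension by $T_R(\sigma)=T_R(\pr\,\sigma)$. By freeness it splits the space into finitely many clopen towers. The classes of a tower are the sets $T\sigma$, where the shape $T$ is fixed and the \emph{base point} $\sigma$ runs through a clopen set. Towers can be subdivided so that finitely many given labellings are constant on their levels. \emph{Whenever we make a choice in each class, we make the same choice throughout such a tower.} All maps defined in this way are continuous.

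\begin{theorem}[\cite{DH}, \cite{KS}]\label{th:tiling}
For every finite $F\subseteq G$ and $\eps>0$, a free system has a tiling $R$ with $\mu(\partial_FR)<\eps$ for all invariant measures $\mu$.
\end{theorem}

The references give disjoint clopen towers with F{\o}lner shapes and a uniformly small remainder; we make the remaining points singleton classes. We may also require $R$ to contain a given tiling $S$. Indeed, let $b(x)$ be the base point of the $S$-class of $x$, and put $H=\bigcup_xT_S(x)$. Apply the theorem to $HF\cup H$ to get $R_0$, and let $x\,R\,y$ mean $b(x)\,R_0\,b(y)$.

We say that $R$ has \emph{small boundary} if it is chosen in this way with $F$ large enough and $\eps$ small enough for the purpose at hand. Then, outside a set of uniformly small measure, the classes are as invariant and as large as we please.

Let $E_Rf(x)$ be the average of $f$ over the class of $x$, and let $M_Ff(x)=|F|^{-1}\sum_{g\in F}f(gx)$. The operator $E_R$ preserves integrals against invariant measures, and
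\[|E_Rf-E_RM_Ff|\le2\|f\|_\infty E_R1_{\partial_FR}.\]
Taking for $F$ a suitable F{\o}lner set gives two standard facts.
\begin{itemize}
\item[(E1)] If $f$ is continuous and $\int f\,d\mu>c$ for all invariant $\mu$, then $E_Rf>c$ on every sufficiently invariant class.
\item[(E2)] On a measure-preserving extension of $X$, let $f$ be a bounded function that is measurable with respect to an ergodic factor. If $R$ has small boundary, then $E_Rf$ is close to $\int f$ in $L^1$.
\end{itemize}

\subsection{Odometers and Toeplitz flows}

Let $G=\Gamma_0\supset\Gamma_1\supset\cdots$ be normal subgroups of finite index with trivial intersection. We call $Z=\varprojlim G/\Gamma_k$ a \emph{free odometer}. On an extension $X$ of $Z$, we write $c_k\colon X\to G/\Gamma_k$ for the coordinates. A minimal extension is \emph{almost one-to-one} if some fibre is a single point.

A \emph{Toeplitz flow over $Z$} is a minimal subshift that is an almost one-to-one extension of $Z$. Such a subshift is generated by a Toeplitz array, and $Z$ is its maximal equicontinuous factor \cite{CP1}.

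\begin{theorem}[\cite{W2}, \cite{CP2}]\label{th:domains}
After passing to a subsequence of $(\Gamma_k)$, there is a F{\o}lner sequence of sets $T_k\ni e$ of representatives for $G/\Gamma_k$ such that $T_l=T_k(T_l\cap\Gamma_k)$ for $k\le l$.
\end{theorem}

Thus the sets $T_kx$ with $c_k(x)=e$ are the classes of an increasing sequence of tilings of $X$.

\subsection{Colourings}

A configuration $\omega$ with values in $\{1,2,3,4\}^k$, defined on a subset of $G$, is \emph{proper} if $\omega(g_jh)_j\ne\omega(h)_j$ whenever $j\le k$ and both sides are defined. In each coordinate a site has at most two neighbours. Hence proper patterns extend to $G$, and conflicts can be removed by recolouring one site at a time.

Let $\Omega_k$ be the subshift of proper configurations. The system $\Omega=\varprojlim\Omega_k$ is free. This use of colourings is familiar in continuous combinatorics (cf.\ \cite{B}). A \emph{$k$-colouring} of a system is a labelling $a$ such that $a^G$ takes values in $\Omega_k$.

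\begin{definition}\label{def:sat}
A system $X$ is \emph{saturated} if for every labelling $\pi$ and every finite $W\subseteq G$ there are $k$, a $k$-colouring $a$ of $X$, and a finite symmetric set $U\supseteq W\cup\{e,g_1,\dots,g_k\}$, such that $a^U$ determines $\pi$ and every proper pattern on $U^4$ occurs for $a$.
\end{definition}

\section{Proofs of the main results}

We first show how to change an action without changing its orbits. Four further lemmas supply the changes we need, and the theorems follow.

\begin{definition}
Let $R$ be a tiling of $X$, and let $p,p'$ be labellings of an extension of $X$ with the same alphabet. We call $p'$ a \emph{$(W,R)$-rearrangement} of $p$ if $p'=p$ on $\partial_WR$, and in each $R$-class every $W$-pattern occurs at the same number of points for $p'$ as for $p$.
\end{definition}

The property passes to subsets of $W$. It implies that $p$ and $p'$ have the same $W$-distribution under every invariant measure.

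Let $[R]_\Sigma$ be the group of homeomorphisms of $\Sigma$ of the form $\sigma\mapsto c(\sigma)\sigma$, with $c$ locally constant and $c(\sigma)\in T_R(\sigma)$. Elements of $[R]_X$ lift to $[R]_\Sigma$ by means of $c\circ\pr$. Elements of $[R]_\Sigma$ restrict along a section $\lambda$ to $[R]_X$ by means of $c\circ\lambda$.

\begin{lemma}\label{lem:match}
Let $S\subseteq R$ be tilings, and let $L$ be a finite symmetric set containing every $T_S(x)$. Let $p$ be a labelling of an extension $\Sigma$ that determines $T_S$, and let $p'$ be an $(L^3,R)$-rearrangement of $p$. There is $\psi\in[R]_\Sigma$ such that
\begin{itemize}
\item[(i)] $p(g\psi\sigma)=p'(g\sigma)$ for $g\in L$;
\item[(ii)] $\psi(g\sigma)=g\psi\sigma$ for $g\in T_S(\psi\sigma)$;
\item[(iii)] $\psi$ fixes $\partial_LR$ pointwise.
\end{itemize}
\end{lemma}

\proc{Proof.} Write $T_S=T\circ p$, and put $T'=T\circ p'$. Every $L$-pattern of $p'$ is an $L$-pattern of $p$. Therefore $T'(g\sigma)=T'(\sigma)g^{-1}$ for $g\in T'(\sigma)$, and the sets $T'(\sigma)\sigma$ partition $\Sigma$. Call them new tiles. Each lies in one $R$-class: for $\sigma\notin\partial_LR$ this follows from $T'(\sigma)\subseteq L$, and for $\sigma\in\partial_LR$ from $p'(\sigma)=p(\sigma)$.

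The \emph{old type} of $\sigma$ is the $LT_S(\sigma)$-pattern of $p$ at $\sigma$. Its \emph{new type} is the $LT'(\sigma)$-pattern of $p'$. Both are given by the same function of the respective $L^2$-patterns. So in each $R$-class every type occurs equally often as an old type and as a new type.

If the new type of $\sigma$ is the old type of $\tau$, then $g\sigma\mapsto g\tau$ maps the new tile of $\sigma$ onto the $S$-class of $\tau$, preserving types. After such a pair is removed, the remaining counts are still equal. Hence all the new tiles in an $R$-class can be matched with its $S$-classes, one pair at a time.

If $\sigma\in\partial_LR$, then $L^2\sigma\subseteq\partial_{L^3}R$ by \eqref{eq:bd}, so the two types of $\sigma$ agree. We begin by matching the tiles of these points with themselves. The resulting map is $\psi$. \ep

Now let $\alpha$ be a free minimal action on the Cantor set $X$, and fix a metric on $X$. A \emph{construction} starts with an extension $\Sigma_1$ of $X$ and the tiling $R_1$ by singletons. For $n=1,2,\dots$ a labelling $q_n$ of $\Sigma_n$ and a finite set $L_n$ are prescribed in terms of the earlier choices. We then make two further choices, in this order.
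\begin{itemize}
\item[(C1)] A labelling $p_n\colon\Sigma_n\to A_n$ that determines $q_n$, and a finite set $W_n\supseteq L_n^3$. For $n>1$ we also require $W_n\supseteq W_{n-1}$, and $p'_{n-1}=r_{n-1}p_n$ for some map $r_{n-1}\colon A_n\to A_{n-1}$.
\item[(C2)] A section $\lambda_n$ of $\Sigma_n$, an extension $\Sigma_{n+1}$ of $X$, a tiling $R_{n+1}\supseteq R_n$, and a labelling $p'_n$ of $\Sigma_{n+1}$ that is a $(W_n,R_{n+1})$-rearrangement of $p_n\lambda_n\pr$.
\end{itemize}
It is essential in the applications that $\lambda_n$ is chosen after $p_n$ and $W_n$.

\begin{proposition}\label{prop:limit}
One can prescribe $q_n$ and $L_n$, with $L_n\nearrow G$, so that every construction yields a free minimal action $\beta\approx\alpha$ and labellings $\ell_n\colon X\to A_n$ with the following properties.
\begin{itemize}
\item[(i)] $\ell_n=r_n\ell_{n+1}$, and the level sets of $\ell_n$ have diameter less than $1/n$.
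\item[(ii)] For every invariant measure, the $W_n$-distribution of $\ell_n$ under $\beta$ equals that of $p_n\lambda_n$ under $\alpha$. In particular, the same $W_n$-patterns occur.
\end{itemize}
\end{proposition}

\proc{Proof.} Alongside the construction we define $\tilde\theta_n\in[R_n]_{\Sigma_n}$, starting with $\tilde\theta_1=\mathrm{id}$. Let $q_n(\sigma)$ record
\begin{itemize}
\item the set $T_{R_n}(\sigma)$;
\item the atom containing $\pr\,\tilde\theta_n\sigma$ in a clopen partition of $X$ of mesh less than $1/n$;
\item the elements $h_i(\sigma)$, $i\le n$, defined by $\tilde\theta_n^{-1}g_i\tilde\theta_n\sigma=h_i(\sigma)\sigma$.
\end{itemize}
Let $L_n$ be a finite symmetric set containing $L_{n-1}$, $g_n$, all $T_{R_n}(\sigma)$ and all $h_i(\sigma)$.

After (C2), let $\theta_n\in[R_n]_X$ be the restriction of $\tilde\theta_n$ along $\lambda_n$. Lemma \ref{lem:match}, applied to $p_n\lambda_n\pr$ and $p'_n$, gives $\tilde\psi_n\in[R_{n+1}]_{\Sigma_{n+1}}$. Lift $\theta_n$ to $\Sigma_{n+1}$ and put $\tilde\theta_{n+1}=\theta_n\tilde\psi_n$. If $\psi_n$ is the restriction of $\tilde\psi_n$ along $\lambda_{n+1}$, then $\theta_{n+1}=\theta_n\psi_n$. Define
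\[\beta_n(g)=\theta_n\alpha(g)\theta_n^{-1},\qquad \ell_n=p_n\lambda_n\theta_n^{-1}.\]
Each $\beta_n$ is free and has the same orbits as $\alpha$. Since $p_n\lambda_n\psi_n=p'_n\lambda_{n+1}$, we have $\ell_n=r_n\ell_{n+1}$. The choice of $q_n$ gives the rest of (i). It also gives:
\begin{itemize}
\item[(a)] For $i\le n$ and each level set $O$ of $\ell_n$, there is $h\in L_n$ with $\alpha(g_i)=\beta_n(h)$ on $O$.
\end{itemize}

For $z=\theta_{n+1}x$ we have $\beta_{n+1}(g)z=\theta_n\psi_n(gx)$ and $\beta_n(g)z=\theta_n(g\psi_nx)$. We claim:
\begin{itemize}
\item[(b)] $\ell_n\beta_{n+1}(g)=\ell_n\beta_n(g)$ for $g\in L_n$.
\item[(c)] If $\beta_n(g)z$ is $R_n$-related to $z$, then $\beta_{n+1}(g)z=\beta_n(g)z$.
\item[(d)] If $g\in L_n$, then $\beta_{n+1}(g)z$ and $\beta_n(g)z$ are equal, or both are $R_{n+1}$-related to $z$.
\end{itemize}
Statements (b) and (c) follow from parts (i) and (ii) of Lemma \ref{lem:match}. For (d), suppose that one of the two points is not related to $z$. Then $g\notin T_{R_{n+1}}(x)$ or $g\notin T_{R_{n+1}}(\psi_nx)$. The bijection $\psi_n$ fixes $\partial_{L_n}R_{n+1}$ pointwise, so in both cases $\psi_nx=x$. Then $gx$ also lies in $\partial_{L_n}R_{n+1}$ and is fixed. This proves (d).

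By (b) and (i), $\beta_n(g)$ converges uniformly to a continuous map $\beta(g)$. Fix $g$ and $z$. Once $g\in L_n$, statements (c) and (d) show that $\beta_n(g)z$ changes at most once more. So it is eventually equal to $\beta(g)z$. It follows that $\beta$ is a free action whose orbits are contained in those of $\alpha$.

Conversely, let $z'=g_iz$. By (a), $z'=\beta_i(h)z$ for some $h\in L_i$. If $\beta_m(h)z=z'$ for all $m\ge i$, then $z'=\beta(h)z$. Otherwise (d) gives $z'\,R_m\,z$ for some $m$. Write $z'=\beta_m(h')z$; then (c) gives $z'=\beta(h')z$. The orbits therefore coincide, and $\beta$ is minimal.

Let $O$ be a level set of $\ell_n$. By (b), $\beta(g)O=\beta_n(g)O$ for $g\in L_n$. Since $\beta_n(g)$ is given piecewise on clopen sets by $\alpha$, the function $1_O-1_{\beta(g)O}$ is an $\alpha$-coboundary. By (a), $\alpha(g_i)O=\beta(h)O$ for $i\le n$ and some $h$, so $1_O-1_{\alpha(g_i)O}$ is a $\beta$-coboundary. Every clopen set is a union of level sets for all large $n$. Hence $\beta\approx\alpha$.

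Finally, $\theta_m$ preserves all invariant measures and conjugates $\alpha$ to $\beta_m$. The $W_m$-distributions of $\ell_m$ under $\beta_m$ and $\beta_{m+1}$ are thus those of $p_m\lambda_m$ and $p'_m\lambda_{m+1}$ under $\alpha$, and these agree. So the $W_n$-distribution of $\ell_n$ under $\beta_m$ is the same for all $m\ge n$. Letting $m\to\infty$ proves (ii). Its last sentence holds because invariant measures have full support. \ep

The next lemma is a standard consequence of the Rokhlin lemma.

\begin{lemma}\label{lem:copy}
Let $\tilde Y$ be a measure-preserving extension of a free action $(Y,\nu)$. Let $a$ be a labelling of $Y$ and $\tilde b$ a labelling of $\tilde Y$. For every finite $V$ and $\eps>0$ there is a labelling $b$ of $Y$ such that the $V$-distributions of $(a,b)$ and $(a,\tilde b)$ are within $\eps$. If $Y$ is a system, $b$ can be taken continuous.
\end{lemma}

\proc{Proof.} By \cite{OW}, $Y$ has a measurable tiling $R$ with finitely many towers and $\nu(\partial_VR)<\eps/2$. Split the base of a tower of shape $T$ according to $a^T$. As $\nu$ is nonatomic, each piece can be split further in the proportions in which $\tilde b^T$ splits its preimage in $\tilde Y$. Define $b$ on the tower accordingly. The contributions to the two $V$-distributions from outside $\partial_VR$ are then equal. For the last statement, approximate $b$ in measure by a continuous labelling. \ep

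\begin{lemma}\label{lem:sat}
There is a free, strictly ergodic, saturated action of $G$ on the Cantor set.
\end{lemma}

\proc{Proof.} First, $\Omega_k$ has an ergodic measure $m_k$ of full support. In each coordinate, give the sites independent uniform arrival times and independent proposed colours. On arrival, a site takes its proposed colour unless a neighbour already has it, and otherwise takes the least available colour. This almost surely defines a factor of a Bernoulli action, and every finite proper pattern has positive probability.

Next fix $k$, a finite set $V$ and $\eps>0$. We claim that $\Omega$ has a $k$-colouring whose $V$-distribution is within $\eps$ of that of $m_k$ under \emph{every} invariant measure. Take a tiling of $\Omega$ with small boundary. For each sufficiently invariant shape $T$, the mean ergodic theorem gives a point of $\Omega_k$ whose $V$-patterns over $T$ have nearly the distribution $m_k$. Copy its restriction to $T$ onto the classes of that shape, and label the other classes arbitrarily. All conflicts lie in a set of uniformly small measure. Take a clopen partition of $\Omega$ whose atoms $O$ satisfy $g_jO\cap O=\varnothing$ for $j\le k$, and recolour the conflicting points one atom at a time. This proves the claim. By continuity, the colouring defines an equivariant map $\Omega_{k'}\to\Omega_k$ for some $k'>k$.

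We use the claim to build an inverse sequence $\Omega_{k_1}\leftarrow\Omega_{k_2}\leftarrow\cdots$, starting from $k_1=1$ and $U_0=\{e\}$. Suppose it is built up to level $n$. Choose a finite symmetric $U_n\supseteq U_{n-1}\cup\{g_1,\dots,g_{k_n}\}$ such that the $U_n$-pattern at level $n$ determines the $U_{n-1}^4$-patterns at all lower levels. Apply the claim with $V=U_n^4$, and with $\eps$ smaller than $1/n$ and than the $m_{k_n}$-measure of every proper pattern on $V$. This gives level $n+1$.

The inverse limit $X$ is free. The partitions of $X$ by $U_n^4$-patterns at level $n$ are increasing and generate the topology. Any two invariant measures are within $2/n$ on the $n$th partition, so $X$ is uniquely ergodic. Every proper pattern on $U_n^4$ has positive measure. Hence $X$ is saturated and its measure has full support. By amenability $X$ is minimal. Being infinite, it is a Cantor set. \ep

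We now turn approximately correct pattern counts into exact ones. Let
\[B=E\times\{1,2,3,4\}^k\times D\]
be a finite alphabet, and let $X_0\subseteq E^G$ be a subshift. Let $V$ be a finite symmetric set containing $e,g_1,\dots,g_k$. Call a pattern or configuration over $B$ \emph{admissible} if its first component occurs in $X_0$ and its second component is proper. For finite $T\subseteq G$ and $u\in B^G$, put $T^\circ=\{h:V^2h\subseteq T\}$. Let $\#_T(u)$ be the vector that counts the patterns $(hu)|_V$, $h\in T$.

\begin{lemma}\label{lem:count}
For $\kappa,\eps>0$ there is $\delta>0$ with the following property. Let $u,v\in B^G$ have the same first component, with $u$ admissible. Suppose that
\begin{itemize}
\item[(i)] $|T\setminus T^\circ|<\delta|T|$ and $\|\#_T(u)-\#_T(v)\|_1<\delta|T|$;
\item[(ii)] every admissible $V^2$-pattern occurs in $v$ at no fewer than $\kappa|T|$ points of $T$.
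\end{itemize}
Then there is an admissible $w$ with $w=u$ outside $T^\circ$ and $\#_T(w)=\#_T(u)$, which differs from $v$ at fewer than $\eps|T|$ points of $T$.
\end{lemma}

\proc{Proof.} The implied constants below depend only on $B$, $V$ and $X_0$.

A \emph{move} changes the last two components of an admissible configuration at one site and keeps it admissible. Its effect on the numbers of $V$-patterns is a vector in $\Z^{B^V}$. This vector depends only on the $V^2$-pattern at the site and on the new symbol. The finitely many move vectors form a symmetric set. Let $\Lambda$ be the subgroup they generate. Subgroups of $\Z^{B^V}$ are undistorted, so each $\Delta\in\Lambda$ is a sum of $O(\|\Delta\|_1)$ move vectors.

Take $v$ on $T^\circ$ and $u$ elsewhere. Since $u$ has no improper patterns, (i) shows that there are $O(\delta|T|)$ conflicts. Remove them by recolouring sites of $T^\circ$, and call the result $w_0$. Then $\Delta=\#_T(u)-\#_T(w_0)$ has norm $O(\delta|T|)$.

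One can pass from $w_0$ to $u$ by moves in $T^\circ$; this is the usual recolouring argument, cf.\ \cite{J}. Treat the sites and colour coordinates in turn. Before giving a site its final colour, recolour any neighbour that currently has this colour. Such a neighbour does not have its own final colour, so it is an untreated site of $T^\circ$. It must avoid at most three colours, so one is available. The third component can be changed freely. Moves in $T^\circ$ only affect patterns at points of $T$. Hence $\Delta\in\Lambda$.

Write $\Delta$ as a sum of $O(\delta|T|)$ move vectors. By (ii), each admissible $V^2$-pattern occurs in $w_0$ at no fewer than $(\kappa-O(\delta))|T|$ sites of $T^\circ$. For small $\delta$ we can therefore choose greedily a suitable site $h$ for each move, with the sets $V^2h$ pairwise disjoint. Performing these moves on $w_0$ gives $w$. It differs from $v$ at $O(\delta|T|)$ points of $T$. \ep

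\begin{lemma}\label{lem:lower}
Let $p\colon X\to A$ be a labelling of a free system, $S$ a tiling, $W$ a finite set and $\eps>0$. There are a tiling $R\supseteq S$ and a $(W,R)$-rearrangement $p'$ of $p$ with $h(p')<\eps$. If an odometer coordinate has the form $c_k=\chi\circ p$, then also $c_k=\chi\circ p'$.
\end{lemma}

\proc{Proof.} Put $N=|A^W|$. Choose a finite symmetric $F$ containing $W$ and every $T_S(x)$, so large that
\[|A|(m+1)^{N+1}\le e^{\eps m/2}\qquad\text{for }m\ge|F|.\]
Take $R\supseteq S$ with small boundary. Replace it by the relation generated by the pairs $(x,gx)\in R$ with $g\in F^2$. This tiling still contains $S$ and has the same $F^2$-boundary.

Define a labelling $\iota$ by $\iota(x)=(p(x),T_R(x)\cap F^2)$ on $\partial_{F^2}R$, and $\iota(x)=*$ elsewhere. Then $\iota^G(x)$ determines the partition of the orbit of $x$ into classes, and the values of $p$ on $\partial_{F^2}R$. The alphabet of $\iota$ does not depend on $R$. If the boundary is small enough, the variational principle gives $h(\iota)<\eps/2$.

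The \emph{key} of a class $C=Tx$ with base point $x$ consists of $T$, the symbol $p(x)$, the values of $p$ on $C\cap\partial_{F^2}R$, and the counts of $W$-patterns over $C\setminus\partial_FR$. It depends only on $T$ and $p^T(x)$. For each key that occurs, select one pattern $p^T(x)$ having that key. Define $p'$ by putting the selected pattern on all classes with that key.

By \eqref{eq:bd}, the $W$-patterns at points of $\partial_FR$ are unchanged. So $p'$ is a $(W,R)$-rearrangement. It preserves $c_k$, because the key includes $p(x)$ and $c_k$ is equivariant.

Given $\iota^G(x)$, we know $p'$ on every class contained in $\partial_{F^2}R$. Any other class has $m\ge|F|$ points. On it, $p'$ is determined by the base point, the symbol there, and the counts. This leaves at most $|A|(m+1)^{N+1}\le e^{\eps m/2}$ possibilities. Counting patterns on F{\o}lner sets gives $h(p')\le h(\iota)+\eps/2<\eps$. \ep

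\proc{Proof of Theorems \ref{th:universal} and \ref{th:extension}.}
We treat both theorems together, using an invariant measure $\eta$ on $X\times Y$.
\begin{itemize}
\item Case I (Theorem \ref{th:universal}): $\alpha$ is given by Lemma \ref{lem:sat}, and $\eta=\mu\times\nu$.
\item Case II (Theorem \ref{th:extension}): $\rho\colon Y\to X$ is the factor map, and $\eta$ is the law of $(\rho y,y)$.
\end{itemize}

Let $b_1,b_2,\dots$ be successively finer labellings of $Y$ that generate its $\sigma$-algebra. We run a construction with $\Sigma_n=X\times D_n^G$ for finite sets $D_n$. We also define labellings $t_n\colon Y\to D_n$ and $\varphi_n\colon Y\to A_n$, starting with $t_1=b_1$. For $n>1$ the labelling $t_n$ will determine $b_n$ and $\varphi_{n-1}$, and we shall have
\begin{equation}\label{eq:ind}
\eta\{(x,y): p'_{n-1}(x,t_n^G(y))\ne\varphi_{n-1}(y)\}<2^{-n}.
\end{equation}
For $n=1$, conditions involving $\varphi_{n-1}$ are omitted.

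\emph{Step 1: local coordinates.} Make the choice (C1) so that $p_n$ also determines $d(e)$, say $d(e)=s_np_n(x,d)$. The value $p_n(x,d)$ depends only on $\pi(x)$ and $d|_W$, for some labelling $\pi$ of $X$ and some finite $W\supseteq W_n$.

In Case I, take $k,a,U$ from Definition \ref{def:sat}, and let $\zeta$ be a constant labelling. In Case II, let $\zeta=\pi$, let $k=0$ (so that $a$ is constant), and let $U\supseteq W$ be finite and symmetric. In both cases let $E$ be the alphabet of $\zeta$, and put
\[X_0=\zeta^G(X),\qquad B=E\times\{1,2,3,4\}^k\times D_n,\qquad V=U^2.\]
There is a map $f\colon B^U\to A_n$ with $p_n(x,d)=f(\zeta^U(x),a^U(x),d|_U)$.

\emph{Step 2: the section and $\varphi_n$.} Let $\tilde Y$ be the product of $(X\times Y,\eta)$ with a Bernoulli action. On $\tilde Y$, obtain $\tilde t$ from $t_n$ by replacing each symbol, independently and with a small positive probability, by a uniformly random one. Put $\tilde u=(\zeta,a,\tilde t\,)$. If the probability is small enough, then by \eqref{eq:ind} the equations
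\begin{equation}\label{eq:event}
s_nf(\tilde u^U)=t_n,\qquad r_{n-1}f(\tilde u^U)=\varphi_{n-1}
\end{equation}
hold outside a set of measure less than $2\cdot2^{-n}$.

Every admissible $V^2$-pattern has positive probability for $\tilde u$. Here we use the noise, the full support of $\mu$, and, in Case I, saturation. Let $2\kappa$ be the least such probability. Put $\eps=2^{-n-3}/|U|$, take $\delta$ from Lemma \ref{lem:count}, and let $\delta'=\min(\delta/5,\kappa/2,2^{-n})$.

Since $\tilde Y$ extends both $X$ and $Y$, we can apply Lemma \ref{lem:copy} twice, with window $V^2$ and accuracy $\delta'$.
\begin{itemize}
\item On $X$ we get a continuous $d_n\colon X\to D_n$ such that $u_n=(\zeta,a,d_n)$ approximates $\tilde u$. Put $\lambda_n(x)=(x,d_n^G(x))$, so that $p_n\lambda_n=f(u_n^U)$.
\item On $Y$ we get $v_n\colon Y\to B$ such that $(t_n,v_n)$ approximates $(t_n,\tilde u)$. In Case II we keep $\zeta\rho$ as the first component and copy only $\tilde t$. Put $\varphi_n=f(v_n^U)$.
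\end{itemize}
In both cases the first components of $u_n(x)$ and $v_n(y)$ agree $\eta$-almost everywhere. Moreover:
\begin{itemize}
\item[(1)] The $W_n$-distributions of $\varphi_n$ and $p_n\lambda_n$ are within $2\cdot2^{-n}$.
\item[(2)] By \eqref{eq:event}, $s_n\varphi_n=t_n$ and $r_{n-1}\varphi_n=\varphi_{n-1}$ outside a set of measure at most $3\cdot2^{-n}$.
\end{itemize}

\emph{Step 3: the rearrangement.} Put $t_{n+1}=(v_n,\varphi_n,b_{n+1})$, and let $D_{n+1}$ be its alphabet. Take $R_{n+1}\supseteq R_n$ with small boundary.

Consider a class in $\Sigma_{n+1}$ with shape $T$ and base point $(x,d)$. Let $u=u_n^G(x)$. Let $v$ be the $B$-component of $d$, with its first component replaced by $\zeta^G(x)$. If the hypotheses of Lemma \ref{lem:count} hold, label the class by the configuration $w$ it provides. Otherwise label the class by $u$. These choices need only the restrictions of $u$ and $v$ to $V^2T$. They therefore define a continuous labelling $w_n\colon\Sigma_{n+1}\to B$.

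The labelling $w_n$ agrees with $u_n\pr$ on $\partial_{V^2}R_{n+1}$. Changes in one class do not affect $V$-patterns at points of another. So $w_n$ and $u_n\pr$ have the same counts of $V$-patterns in each class. Since $UW_n\subseteq V$, it follows from this and \eqref{eq:bd} that $p'_n=f(w_n^U)$ is a $(W_n,R_{n+1})$-rearrangement of $p_n\lambda_n\pr$. This completes (C2).

Apply (E2) on $(X\times Y,\eta)$ to the ergodic factors $X$ and $Y$. If the boundary is small enough, then outside a union of classes of measure less than $\eps$ the following holds. The class is $(V^2,\delta)$-invariant, and the empirical $V^2$-distributions of $u_n$ and $v_n$ on it are within $2\delta'$ of the $V^2$-distribution of $\tilde u$. Lemma \ref{lem:count} applies to all these classes. Thus $w_n(x,t_{n+1}^G(y))\ne v_n(y)$ with probability less than $2\eps$. As $2\eps|U|<2^{-n-1}$, we obtain \eqref{eq:ind} for $n+1$.

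\emph{Step 4: the isomorphism.} Let $\beta$ and $\ell_n$ be given by Proposition \ref{prop:limit}. By (1), (2) and the Borel--Cantelli lemma, for almost every $y$ and all large $n$ the equations in (2) hold at $y$, and $\varphi_n^{W_n}(y)$ occurs as a pattern of $\ell_n$ under $\beta$. Hence there is a unique $\xi(y)\in X$ with
\[\ell_n(\xi(y))=\varphi_n(y)\qquad\text{for all large }n.\]

Fix $g$. For large $n$ there is $z_n\in X$ with $\ell_n(z_n)=\varphi_n(y)$ and $\ell_n(\beta(g)z_n)=\varphi_n(gy)$. Passing to the limit gives $\xi(gy)=\beta(g)\xi(y)$. By (1), $\xi$ sends $\nu$ to $\mu$. Finally, for almost every $y$ we have $t_n(y)=s_n\ell_n\xi(y)$ for large $n$, and $t_n$ determines $b_m$ for $m\le n$. So every $b_m$ is measurable with respect to $\xi$, and $\xi$ is an isomorphism.

In Case I, $\beta$ is strictly ergodic because $\beta\approx\alpha$. \ep

\proc{Proof of Theorem \ref{th:entropy}.}
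\emph{Step 1: lowering the entropy to zero.} Run a construction with $\Sigma_n=X$ and $\lambda_n=\mathrm{id}$. By Lemma \ref{lem:lower} we can choose $p'_n$ with $h(p'_n)<1/n$. Then take for $W_{n+1}$ a F{\o}lner set, containing the prescribed sets, with
\[\log N_{W_{n+1}}(p'_n)<|W_{n+1}|/n.\]
By Proposition \ref{prop:limit}, $\ell_n$ has the same $W_{n+1}$-patterns under $\beta$ as $p'_n$ has under $\alpha$. By \eqref{eq:inf} its entropy is less than $1/n$. So $\beta$ has entropy zero. Since $\approx$ is transitive, we may now assume that $\alpha$ has entropy zero.

\emph{Step 2: raising the entropy to $t$.} Fix a finite set $D$ with $\log|D|>t$. We run a construction with
\[X\times D^G=\Sigma_1\supseteq\Sigma_2\supseteq\cdots\]
of the following form. Each $R_n$-class $C$ in $X$ is assigned a nonempty set $\mathcal A_n(C)\subseteq D^C$ of words, in a locally constant way. A point $(x,d)$ lies in $\Sigma_n$ if the function $gx\mapsto d(g)$ restricts to a word of $\mathcal A_n(C)$ on every class $C$ in the orbit of $x$. For $x\in C$ put
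\[\tau_n(x)=|C|^{-1}\log|\mathcal A_n(C)|.\]
We maintain the inequality $\int\tau_n\,d\mu>t$ for all invariant $\mu$. It holds for $n=1$.

At step $n$, choose $0<\gamma<1/n$ with $\int\tau_n\,d\mu\ge t+5\gamma$ for all $\mu$. Make the choice (C1) so that $p_n(x,d)$ determines $d(e)$, and determines $x$ to within $1/n$. Take a finite symmetric $F\supseteq W_n$ such that $p_n^{W_n}(x,d)$ depends only on $x$ and $d|_F$. Take $R_{n+1}\supseteq R_n$ with small boundary.

For an $R_{n+1}$-class $C$, let $\mathcal A(C)$ be the product of the sets $\mathcal A_n(C')$ over the $R_n$-classes $C'\subseteq C$. Call two words of $\mathcal A(C)$ \emph{similar} if they agree on $C\cap\partial_{F^2}R_{n+1}$ and give the same counts of $W_n$-patterns of $p_n$ over $C\setminus\partial_FR_{n+1}$. These counts depend only on the word.

Suppose $C$ is sufficiently invariant. Then $|\mathcal A(C)|\ge e^{(t+4\gamma)|C|}$ by (E1). The number of similarity classes is at most
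\[|D|^{|C\cap\partial_{F^2}R_{n+1}|}\,(|C|+1)^{|A_n^{W_n}|}\le e^{\gamma|C|}.\]
So some similarity class has at least $e^{(t+3\gamma)|C|}$ words. Choose a subset $\mathcal A_{n+1}(C)$ of it with
\begin{equation}\label{eq:size}
e^{(t+\gamma)|C|}\le|\mathcal A_{n+1}(C)|\le e^{(t+2\gamma)|C|}.
\end{equation}
For every other class, let $\mathcal A_{n+1}(C)$ consist of one word of $\mathcal A(C)$. If the boundary is small enough, then $\int\tau_{n+1}\,d\mu>t$ for all $\mu$. Also $\tau_{n+1}\le t+2/n$ everywhere.

Selecting one word from each $\mathcal A_{n+1}(C)$ defines a section $\lambda_n$ with values in $\Sigma_{n+1}\subseteq\Sigma_n$. Let $p'_n$ be the restriction of $p_n$ to $\Sigma_{n+1}$. By similarity and \eqref{eq:bd}, it is a $(W_n,R_{n+1})$-rearrangement of $p_n\lambda_n\pr$. This completes (C2).

\emph{Step 3: identifying the limit.} Put $\Sigma=\bigcap_n\Sigma_n$, and let $\beta,\ell_n$ be given by Proposition \ref{prop:limit}. For $\sigma\in\Sigma$ we have $r_np_{n+1}(\sigma)=p_n(\sigma)$. The pattern $p_n^{W_n}(\sigma)$ occurs for $p_n\lambda_n$, hence for $\ell_n$ under $\beta$. As in the preceding proof, the equations $\ell_n(\xi(\sigma))=p_n(\sigma)$ define an equivariant map $\xi\colon\Sigma\to(X,\beta)$, which is now continuous. It is injective because the $p_n$ separate points, and onto because $\beta$ is minimal. So $\beta$ is conjugate to $\Sigma$.

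Fix $n$. Along F{\o}lner sets $H$, and uniformly in $x$, the number of patterns $d|_H$ with $(x,d)\in\Sigma_n$ is
\[\exp\Big(\sum_{g\in H}\tau_n(gx)+o(|H|)\Big).\]
The tiling $R_n$ and the sets $\mathcal A_n$ are determined by a labelling of $X$, and $X$ has entropy zero. Hence the entropy of $\Sigma$ is at most $\max\tau_n$ for every $n$, so it is at most $t$.

In the other direction, the labelling $d(e)$ has entropy at least $t$ on every $\Sigma_n$. For each finite $H$ it has the same $H$-patterns on $\Sigma$ as on $\Sigma_n$ for large $n$. By \eqref{eq:inf}, its entropy on $\Sigma$ is at least $t$. \ep

\proc{Proof of Theorem \ref{th:toeplitz}.}
We repeat the proof of Theorem \ref{th:entropy} with some additions.

\emph{Keeping the odometer in Step 1.} Let $\{x_0\}$ be a fibre of $X\to Z$. Choose $k_1<k_2<\cdots$ so that $p'_n$ is constant on the set $\{c_{k_{n+1}}=c_{k_{n+1}}(x_0)\}$. Require $p_n$ to determine $c_{k_n}$, say $c_{k_n}=\chi_np_n$. By Lemma \ref{lem:lower}, also $c_{k_n}=\chi_np'_n$.

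By Proposition \ref{prop:limit}(ii), the maps $\chi_n\ell_n$ are compatible and $\beta$-equivariant. They define a factor map $(X,\beta)\to Z$. On its fibre over $(c_k(x_0))_k$, each $\ell_n$ has the constant value $p'_n(x_0)$. That fibre is therefore a single point.

So we may assume that $\alpha$ has entropy zero. We again let $\{x_0\}$ denote a fibre.

\emph{Coding $X$ in Step 2.} Let $R_n$ be the tiling with shape $T_{j_n}$ from Theorem \ref{th:domains}, where $0=j_1<j_2<\cdots$ increases rapidly. All classes are then sufficiently invariant, so $\tau_n>t$ everywhere. We choose $\gamma$ with $\tau_n\ge t+5\gamma$.

Regard the sets $\mathcal A_n(C)$ as subsets of $D^{T_{j_n}}$. We arrange inductively that any two of them are equal or disjoint. Each has at least two words. So we can mark the words with $0$ or $1$ in such a way that every $\mathcal A_n(C)$ contains both marks.

Put $Q=\Gamma_{j_n}/\Gamma_{j_{n+1}}$. The coordinate $c_{j_{n+1}}$ identifies the base points of the $R_n$-classes inside one $R_{n+1}$-class with $Q$. If $j_{n+1}$ is large, there are disjoint sets $S_0,S_1\subseteq Q$, of as small a density as we please, with
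\begin{equation}\label{eq:sync}
S_0^{-1}S_1=Q\setminus\{e\}.
\end{equation}
Indeed, put each element independently into $S_0$ or $S_1$, with probability $\eps$ each. For $q\ne e$ there are at least $|Q|/3$ disjoint pairs $\{s,sq\}$. So \eqref{eq:sync} fails with probability at most $|Q|(1-\eps^2)^{|Q|/3}$, which tends to zero. Let $S_2\subseteq Q$ consist of the coordinates of the base points of the $R_n$-classes of $x_0,g_1x_0,\dots,g_nx_0$. We may assume that $S_0\cup S_1\cup S_2$ has density at most $\gamma/\log|D|$.

Before forming the product $\mathcal A(C)$, reduce each factor indexed by $S_0\cup S_1\cup S_2$ to a single word. On $S_0$ use a word with mark $0$, and on $S_1$ a word with mark $1$. We still have $|\mathcal A(C)|\ge e^{(t+4\gamma)|C|}$.

Before choosing $j_{n+1}$, fix a labelling $\pi_n$ of $X$, with level sets of diameter less than $1/n$, such that $\mathcal A_n$ and $p_n^{W_n}(x,d)$ depend on $x$ only through $\pi_n(x)$. The large similarity class can be chosen to depend only on the pattern of $\pi_n$ on $C$. As $X$ has entropy zero, there are at most $e^{\gamma|C|}$ such patterns when $j_{n+1}$ is large. Each large similarity class has at least $e^{(t+3\gamma)|C|}$ words. We can thus choose the sets in \eqref{eq:size} one pattern at a time, so that different patterns get disjoint sets. This keeps the induction going.

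\emph{The limit is a Toeplitz flow.} Let $(x,d)$ and $(x',d)$ lie in $\Sigma$. We show by induction that $c_{j_n}(x)=c_{j_n}(x')$. This is trivial for $n=1$. Assuming it for $n$, translate so that both coordinates are $e$. Let $q,q'\in Q$ be the next coordinates of $x$ and $x'$. If $q\ne q'$, then \eqref{eq:sync} gives $g\in\Gamma_{j_n}$ with $gq\in S_0$ and $gq'\in S_1$. The word $(gd)|_{T_{j_n}}$ would then have both marks, which is impossible.

Thus $x$ and $x'$ occupy the same position in their $R_{n+1}$-classes, and these classes carry the same word. By disjointness, $\pi_n(x)=\pi_n(x')$. This holds for all $n$, so $x=x'$. Hence $\Sigma$ is conjugate to its projection in $D^G$, which is a subshift.

Finally, the restrictions on $S_2$ leave only one $d$ over $x_0$. So $\Sigma\to Z$ is almost one-to-one, and $\Sigma$ is a Toeplitz flow over $Z$ of entropy $t$. \ep

\section{Examples}

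\begin{example}\rm
Let $Z$ be a free odometer. Since $G$ acts transitively on each $G/\Gamma_k$, the group $K^0(Z)$ is the rational group
\[\{m/[G:\Gamma_k] : m\in\Z,\ k\ge0\}.\]
For the first Grigorchuk group and its level stabilizers this is $\Z[1/2]$. By Theorem \ref{th:toeplitz}, that group has strictly ergodic Toeplitz flows of every finite entropy, all orbit equivalent to the odometer and all with $K^0=\Z[1/2]$. By Theorem \ref{th:extension}, the same orbits carry a strictly ergodic model of the product of the odometer with any Bernoulli action.
\end{example}

\begin{example}\rm
Let $G$ be residually finite and let $K$ be a metrizable Choquet simplex. Cortez and Petite \cite{CP2} construct a Toeplitz flow over a free odometer whose invariant measures form a simplex affinely homeomorphic to $K$. By Theorem \ref{th:toeplitz}, its entropy can be changed to any finite value while the simplex, the odometer, the orbits and the ordered $K^0$-group stay the same. For $G=\Z$, compare \cite[Theorem 2.4]{H}.
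\end{example}

\begin{example}\rm
Let $G=\Z^2$. Theorem \ref{th:universal} gives strictly ergodic models of a Bernoulli shift, a free odometer and a free ergodic action by circle rotations, all on one Cantor set and all with the same orbits.

The action $\alpha$ in that theorem cannot be arbitrary. For $G=\Z$, the unital group $K^0$ determines the rational continuous eigenvalues (see \cite{O}, \cite{H}). So if $\alpha$ is a Toeplitz flow, no $\beta\approx\alpha$ is weakly mixing.
\end{example}

\end{document}
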